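\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[Hyperbolic cylindrical ends]{Hyperbolic cylindrical ends\\ and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-dual deformation complex on $\R\times Y$, where $Y$ ranges over all finite covers of a closed hyperbolic $3$-manifold. We give a Galois-theoretic condition under which no finite cover carries a nonzero traceless Codazzi tensor. The Kovalev--Singer conjecture then holds throughout the commensurability class, and the flat conformal and projective structures of every finite cover are locally rigid. We also prove that if some finite cover bounds an oriented conformally flat or hyperbolic $4$-manifold, then the invariant trace field is closed under complex conjugation. Both results apply to the Weeks manifold and to infinitely many non-arithmetic commensurability classes. For arithmetic manifolds we determine exactly when Codazzi tensors appear on a finite cover.
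\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^4,g)$ be an oriented Riemannian four-manifold. The Hodge star splits its Weyl tensor as $W=W^++W^-$. The metric is \emph{self-dual} if $W^-=0$, and \emph{locally conformally flat} (LCF) if $W=0$. Many of the known self-dual metrics come from the gluing theorems of Donaldson--Friedman, Floer and Kovalev--Singer \cite{DF,Floer,KS}. In the analytic approach the pieces are joined along long cylinders, which leads to the following class of spaces.

\begin{definition}
A connected oriented manifold $(M^4,g)$ is \emph{asymptotically cylindrical} (AC) if the complement of a compact set is a finite union of ends $(0,\infty)\times Y_i$, where $Y_i$ is closed and has constant curvature $1$, $0$ or $-1$, and $g-(dt^2+g_{Y_i})$ tends to zero with all derivatives as $t\to\infty$. The $Y_i$, with the boundary orientation, are the \emph{cross-sections}.
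\end{definition}

The linear theory is governed by the deformation complex
\begin{align}
\Gamma(T^*M)\xrightarrow{\ \mathcal K\ }\Gamma(S^2_0T^*M)\xrightarrow{\ \mathcal D\ }\Gamma(S^2_0\Lambda^2_-),
\end{align}
where $\mathcal K$ is the conformal Killing operator and $\mathcal D$ is the linearization of $W^-$. Let $H^2_+(\R\times Y)$ be the space of solutions of $\mathcal D^*Z=0$ on the cylinder which grow more slowly than every exponential. Kovalev and Singer conjectured that this space vanishes when $Y$ is a hyperbolic rational homology sphere \cite[Conjecture 4.11]{KS}. Ache and Viaclovsky \cite{AV} showed that for closed oriented hyperbolic $Y$,
\begin{align}\label{AV}
\dim H^2_+(\R\times Y)=b_1(Y)+2\dim H^1_C(Y).
\end{align}
Here $H^1_C(Y)$ is the space of traceless symmetric $2$-tensors $B$ satisfying the Codazzi equation $d^\nabla B=0$. They deduced that the conjecture holds for infinitely many $Y$ and fails for infinitely many others.

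This leaves two basic questions about a given hyperbolic cross-section. When is $H^1_C(Y)$ nonzero? When can the end be closed off by an LCF manifold? Nonzero Codazzi tensors arise from embedded totally geodesic surfaces \cite{Laf,JM}, and fillings arise from embeddings into arithmetic $4$-manifolds \cite{LR01,KRS}. Both constructions are usually applied after passing to a finite cover. In the other direction, the vanishing theorems of \cite{Kap,Sca} and the $\eta$-invariant obstruction of \cite{LR00} concern one manifold at a time, and are not inherited by its covers. Since every closed hyperbolic $3$-manifold is virtually Haken and virtually fibered \cite{Agol}, it is natural to ask whether a Codazzi tensor, or a filling, always exists virtually. We show that the answer is no in both cases.

To state the results, let $Y$ be a closed oriented hyperbolic $3$-manifold and $\Gamma=\pi_1(Y)$. Let $\rho:\Gamma\to SL(2,\C)$ be a lift of the holonomy, which exists by \cite{Cul}, and let $\bar\rho$ be its complex conjugate. The \emph{invariant trace field}
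\begin{align}
k=\Q\big(\tr\rho(\gamma^2):\gamma\in\Gamma\big)\subset\C
\end{align}
is a non-real number field which is unchanged on passing to a finite cover \cite[Chapter 3]{MR}. We write $\bar k$ for its image under complex conjugation. If $R$ is a matrix representation and $\tau$ is a field automorphism of $\C$, then $R^\tau$ denotes the result of applying $\tau$ to the entries of $R$.

\begin{definition}
We say that $Y$ satisfies \emph{condition} (U) if there is a $\tau\in\Aut(\C)$ which fixes $k$ pointwise and for which $\bar\rho^{\,\tau}$ has bounded image in $SL(2,\C)$.
\end{definition}

Condition (U) depends only on the commensurability class of $Y$, and it implies $k\neq\bar k$; see Lemma \ref{comm}.

\subsection{Vanishing on all finite covers}

Our first result is the following.

\begin{theorem}\label{vanish}
Suppose that $Y$ satisfies {\rm(U)}, and let $Y'$ be any closed oriented hyperbolic manifold commensurable with $Y$. Then
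\begin{align}
H^1(\pi_1(Y'),V)=0
\end{align}
for every finite-dimensional representation $V$ of the real Lie group $SL(2,\C)$ with no trivial summand. In particular, $H^1_C(Y')=0$.
\end{theorem}

\begin{corollary}\label{rigid}
Let $Y$ and $Y'$ be as in Theorem \ref{vanish}.
\begin{enumerate}
\item[(a)] We have $\dim H^2_+(\R\times Y')=b_1(Y')$. Thus the Kovalev--Singer conjecture holds for every rational homology sphere commensurable with $Y$.
\item[(b)] The holonomy of $Y'$ is locally rigid in $SO(4,1)$, in $PGL(4,\R)$ and in $SU(3,1)$. In particular, no finite cover of $Y$ admits a nontrivial small deformation of its flat conformal structure or of its real projective structure.
\end{enumerate}
\end{corollary}

In the terminology of Cooper, Long and Thistlethwaite \cite{CLT}, part (b) says that no finite cover of $Y$ flexes.

\subsection{Conformally flat fillings}

The obstruction to a filling needs only the weaker hypothesis $k\neq\bar k$. This holds, for example, whenever $[k:\Q]$ is odd.

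\begin{theorem}\label{fill}
Let $(M^4,g)$ be LCF and AC, with at least one hyperbolic cross-section. Suppose that all of its hyperbolic cross-sections are finite covers of $Y$, with the lifted orientation. Then $k=\bar k$.

In particular, if $k\neq\bar k$, then no closed manifold commensurable with $Y$ is the totally geodesic boundary of an oriented hyperbolic $4$-manifold of finite volume.
\end{theorem}

\begin{remark}
Long and Reid \cite{LR00} proved that a closed hyperbolic $3$-manifold which bounds geometrically has integral $\eta$-invariant. To exclude all finite covers by that method one would need $\eta(Y)$ to be irrational, and we know of no example for which this has been proved; compare \cite{NY}.
\end{remark}

The same argument shows that the cobordism group of hyperbolic $3$-manifolds defined by LCF manifolds has infinite rank.

\begin{corollary}\label{rank}
There are closed oriented hyperbolic manifolds $Y_1,Y_2,\dots$ with the following property. If every hyperbolic cross-section of an AC, LCF manifold is a copy of some $\pm Y_j$, then for each $j$ the two orientations of $Y_j$ occur equally often.
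\end{corollary}

\subsection{Examples}

For arithmetic cross-sections the first question has a complete virtual answer.

\begin{theorem}\label{arith}
For a closed oriented arithmetic hyperbolic $3$-manifold $Y$, the following are equivalent.
\begin{enumerate}
\item[(a)] $k\neq\bar k$.
\item[(b)] $Y$ satisfies {\rm(U)}.
\item[(c)] $H^1_C(Y')=0$ for every finite cover $Y'$ of $Y$.
\end{enumerate}
\end{theorem}

The Weeks manifold is arithmetic and its invariant trace field is cubic \cite{MR}. Hence all of the above conclusions apply to it. Arithmeticity is not needed, however.

\begin{theorem}\label{nonarith}
\begin{enumerate}
\item[(a)] The integral homology sphere obtained by $1/2$-surgery on the figure-eight knot is non-arithmetic and satisfies {\rm(U)}.
\item[(b)] Let $O_n$ be the orbifold obtained by $(n,n)$-surgery on the figure-eight knot. For all large $n$, every closed oriented manifold covering $O_n$ is non-arithmetic and satisfies {\rm(U)}. These manifolds lie in infinitely many commensurability classes.
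\end{enumerate}
\end{theorem}

\subsection{Remarks and outline of the paper}

The proofs rest on one observation. The flat bundle behind both questions is $\R^{3,1}\otimes\C=\rho\otimes\bar\rho$, and an automorphism of $\C$ can fix the first factor while moving the second.

Transporting cohomology by $\Aut(\C)$ is a standard device in the theory of arithmetic groups; see \cite{Har,BV}. For congruence groups, the vanishing in Theorem \ref{arith} is implicit in that theory. The point here is that the device needs neither the congruence property nor arithmeticity. The Weitzenb\"ock argument is due to Matsushima--Murakami and Raghunathan \cite{MM,Rag}. The invariants used for Theorem \ref{fill} are Borel regulators of the conjugation-invariant part of the Bloch invariant, which was studied by Neumann and Yang \cite{NY}. We show that they obstruct LCF fillings, and combine this with volume rigidity. The implication (c)$\Rightarrow$(a) of Theorem \ref{arith} follows the method of Labesse--Schwermer and Clozel \cite{LS,Clo}.

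We do not determine which non-arithmetic manifolds virtually carry Codazzi tensors, and we do not prove a converse to Theorem \ref{fill}.

Section \ref{galsec} collects the facts about Galois conjugates. Sections \ref{weitsec} and \ref{volsec} contain the vanishing theorem and the filling obstruction. The examples are treated in Sections \ref{arithsec} and \ref{eightsec}, and the proofs of the main theorems are completed in Section \ref{proofsec}. Section \ref{gluesec} records consequences for gluing. The Appendix computes a Galois group.

\section{Galois conjugates of the holonomy}\label{galsec}

Every embedding of a subfield of $\overline\Q$ into $\C$ extends to an element of $\Aut(\C)$. We use this without further comment. By $\bar\rho^{\,\tau}$ we always mean $(\bar\rho)^\tau$.

\begin{lemma}\label{transport}
For any $R:\Gamma\to GL(m,\C)$ and $\tau\in\Aut(\C)$, the spaces $H^1(\Gamma,R)$ and $H^1(\Gamma,R^\tau)$ have the same dimension.
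\end{lemma}

\begin{proof}
Applying $\tau$ to the values of a cochain is a $\tau$-semilinear isomorphism of cochain complexes.
\end{proof}

\begin{lemma}\label{sign}
If $\tau,\tau'\in\Aut(\C)$ agree on $k$, then $\rho^\tau$ is conjugate to $\epsilon\,\rho^{\tau'}$ for some character $\epsilon:\Gamma\to\{\pm1\}$.
\end{lemma}

\begin{proof}
The representation $\operatorname{Ad}\rho$ on $\mathfrak{sl}(2,\C)$ is irreducible, and its character $\tr\rho(\gamma^2)+1$ takes values in $k$. Hence $\operatorname{Ad}\rho^\tau$ and $\operatorname{Ad}\rho^{\tau'}$ are irreducible with the same character, so they are isomorphic. By Schur's lemma an isomorphism preserves the Killing form up to a scalar. After rescaling, it lies in $SO(3,\C)=PSL(2,\C)$. Thus $\rho^\tau$ and $\rho^{\tau'}$ are conjugate in $PSL(2,\C)$.
\end{proof}

\begin{lemma}\label{comm}
Condition {\rm(U)} is a commensurability invariant, and it implies $k\neq\bar k$.
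\end{lemma}

\begin{proof}
Neither $k$ nor the boundedness of $\bar\rho^{\,\tau}$ is affected by conjugating $\rho$, by changing the lift, or by passing to a subgroup of finite index. Reversing the orientation exchanges $\rho$ with $\bar\rho$ and $k$ with $\bar k$. In that case we replace $\tau$ by $c\tau c$, where $c$ is complex conjugation.

If $k=\bar k$ and $\tau$ fixes $k$, then $\tau c$ and $c$ agree on $k$. By Lemma \ref{sign}, $\bar\rho^{\,\tau}$ is conjugate to $\epsilon\bar\rho$, which is unbounded.
\end{proof}

\section{A Weitzenb\"ock formula}\label{weitsec}

Write $\mathfrak{sl}(2,\C)=\mathfrak{su}(2)\oplus\mathfrak p$, where $\mathfrak p$ consists of the Hermitian matrices. Let $V$ be a finite-dimensional representation of the real group $SL(2,\C)$. Choose an inner product on $V$ for which $\mathfrak{su}(2)$ acts by skew-adjoint operators and $\mathfrak p$ by self-adjoint operators. The flat bundle over $Y$ defined by $V$ is associated to the spin frame bundle $\rho(\Gamma)\backslash SL(2,\C)$, and its flat connection is
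\begin{align}
D=\nabla+\Phi.
\end{align}
Here $\nabla$ is induced by the Levi-Civita connection, and $\Phi$ is the parallel $1$-form given by the action of $\mathfrak p\cong T_yY$. The same description holds after tensoring with a flat unitary bundle $U$.

In an orthonormal frame, put $\Phi_j=\Phi(e_j)$ and
\begin{align}
T=\sum_j e^j\wedge\Phi_j,\qquad T^*=\sum_j\iota_{e_j}\Phi_j,
\end{align}
so that $d^D=d^\nabla+T$. By Hodge theory, $H^1(\Gamma,V\otimes U)$ is the space of $1$-forms annihilated by $d^D$ and its adjoint. We call these forms harmonic.

\begin{proposition}\label{harm}
A $1$-form $\alpha$ with values in $V\otimes U$ is harmonic if and only if
\begin{align}
d^\nabla\alpha=0,\qquad (d^\nabla)^*\alpha=0,\qquad T\alpha=0,\qquad T^*\alpha=0.
\end{align}
\end{proposition}

\begin{proof}
We have $d^\nabla=\sum e^j\wedge\nabla_j$ and $(d^\nabla)^*=-\sum\iota_{e_j}\nabla_j$. Since $\Phi$ is parallel,
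\begin{align*}
d^\nabla T^*+T^*d^\nabla=\sum_j\Phi_j\nabla_j=-\big((d^\nabla)^*T+T(d^\nabla)^*\big).
\end{align*}
The cross terms in the Laplacian of $d^D$ therefore cancel, and
\begin{align*}
\|d^D\alpha\|^2+\|(d^D)^*\alpha\|^2=\|d^\nabla\alpha\|^2+\|(d^\nabla)^*\alpha\|^2+\|T\alpha\|^2+\|T^*\alpha\|^2.
\end{align*}
The proposition follows.
\end{proof}

The first consequence is a well-known identification; compare \cite{Laf}.

\begin{proposition}\label{codazzi}
We have $H^1(\Gamma,\R^{3,1})\cong H^1_C(Y)$.
\end{proposition}

\begin{proof}
The bundle is $TY\oplus\R$, with $\Phi(X)(v,u)=(uX,\langle X,v\rangle)$. Write $\alpha(X)=(BX,\xi(X))$. Then
\begin{align*}
(T\alpha)(X,X')&=\big(\xi(X')X-\xi(X)X',\ \langle X,BX'\rangle-\langle X',BX\rangle\big),\\
T^*\alpha&=(\xi^\sharp,\tr B).
\end{align*}
These vanish exactly when $\xi=0$ and $B$ is symmetric and traceless. The equation $d^\nabla\alpha=0$ is then the Codazzi equation. Tracing it gives $(d^\nabla)^*\alpha=0$.
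\end{proof}

\begin{proposition}\label{acyclic}
Let $a\geq1$, and let $U$ be a finite-dimensional unitary representation of $\Gamma$. Then $H^1(\Gamma,S^a\rho\otimes U)=0$, where $S^a$ denotes the symmetric power.
\end{proposition}

\begin{proof}
The halves of the Pauli matrices form an orthonormal basis of $\mathfrak p$. As $S^a$ is holomorphic,
\begin{align*}
[\Phi_j,\Phi_l]=\sqrt{-1}\sum_m\epsilon_{jlm}\Phi_m,\qquad\sum_j\Phi_j^2=\frac{a(a+2)}4.
\end{align*}
Let $\alpha$ be harmonic. By Proposition \ref{harm}, $\Phi_j\alpha_l=\Phi_l\alpha_j$ and $\sum\Phi_j\alpha_j=0$. Therefore
\begin{align*}
\frac{a(a+2)}4\,\alpha_l=\sum_j\Phi_j\Phi_l\alpha_j=\Phi_l\sum_j\Phi_j\alpha_j+\sqrt{-1}\sum_{j,m}\epsilon_{jlm}\Phi_m\alpha_j.
\end{align*}
The first term on the right is zero. So is the second, because $\Phi_m\alpha_j$ is symmetric in $m$ and $j$. Hence $\alpha=0$.
\end{proof}

\section{The volume of a flat bundle}\label{volsec}

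Let $E$ be a flat complex vector bundle with holonomy $R$, and let $h$ be a Hermitian metric on $E$. In local parallel frames, the expression $\theta=h^{-1}dh$ defines a $1$-form with values in $\operatorname{End}(E)$. Since $d\theta=-\theta^2$ and $\tr\theta^4=0$, the $3$-form $\tr\theta^3$ is closed. Up to a constant it represents the Borel class of $E$. If the base is a closed oriented $3$-manifold $N$, we set
\begin{align}
b(R)=\int_N\tr\theta^3.
\end{align}
Stokes' theorem on $N\times[0,1]$ shows that $b(R)$ does not depend on $h$. It is additive for direct sums and is multiplied by the degree under finite covers.

For $R:\pi_1(N)\to SL(2,\C)$, let $\vol(R)$ be the integral over $N$ of the pull-back of the volume form of $\HH^3$ by an $R$-equivariant map $\widetilde N\to\HH^3$. This depends only on the image of $R$ in $PSL(2,\C)$, up to conjugacy, and it vanishes if $R$ is bounded. For the holonomy of $Y$ we have $\vol(\rho)=\Vol(Y)=-\vol(\bar\rho)$.

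\begin{lemma}\label{borel}
\begin{enumerate}
\item[(a)] The number $b(R)$ depends only on the character of $R$.
\item[(b)] If $\pi_1(N)$ is virtually abelian, then $b(R)=0$.
\item[(c)] There is a constant $c_0\neq0$ such that, for any representations $R_1,R_2$ into $SL(2,\C)$,
\begin{align*}
b(R_1\otimes R_2)=c_0\big(\vol(R_1)+\vol(R_2)\big).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The character determines the semisimplification. So for (a) it suffices to show that $b$ is unchanged when an extension is split. Let $E'\subset E$ be a flat subbundle with quotient $E''$. In a smooth splitting the connection is $D'\oplus D''+A$, with $A$ off-diagonal. The connections $D'\oplus D''+sA$ are flat, and they are gauge equivalent for $s\neq0$. For fixed $h$ the integral is continuous in $s$. Letting $s\to0$ proves (a).

For (b), pass to a finite cover with abelian fundamental group. The semisimplification is then a sum of line bundles, and for a line bundle $\theta^3=0$.

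For (c), choose metrics of determinant one. Such a metric is an equivariant map to $\HH^3=SL(2,\C)/SU(2)$, and $\tr\theta_j^3$ is the pull-back of an invariant $3$-form on $\HH^3$. This form is nonzero, since the product of the three Pauli matrices has nonzero trace. Hence $b(R_j)$ is a fixed nonzero multiple of $\vol(R_j)$. For the product metric, $\theta=\theta_1\otimes1+1\otimes\theta_2$ and $\tr\theta_j=0$. Thus $\tr\theta^3=2\tr\theta_1^3+2\tr\theta_2^3$.
\end{proof}

For $\tau\in\Aut(\C)$, define
\begin{align}
v_\tau(Y)=\vol(\rho^\tau)+\vol(\bar\rho^{\,\tau}).
\end{align}
This number changes sign with the orientation of $Y$ and is multiplied by the degree under finite covers. It vanishes when $\tau$ is the identity, but need not vanish for other $\tau$.

\begin{proposition}\label{stokes}
Let $(M^4,g)$ be LCF and AC, with hyperbolic cross-sections $Y_1,\dots,Y_m$ and any number of flat or spherical ones. Then
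\begin{align}
\sum_{i=1}^m v_\tau(Y_i)=0\qquad\text{for every }\tau\in\Aut(\C).
\end{align}
\end{proposition}

\begin{proof}
Let $R:\pi_1(M)\to SO(5,1)\subset GL(6,\C)$ be the holonomy of the flat conformal structure. It is the holonomy of the tractor connection, whose coefficients are local expressions in the $2$-jet of $g$ \cite{BEG}.

We first find the character of $R$ on $\pi_1(Y_i)$. For the exact cylinder, the developing map $\R\times\HH^3\to S^4$ sends $(t,y)$ to the null line through $(y,\cos t,\sin t)\in\R^{3,1}\oplus\R^2$. The complexified holonomy of the cylinder is therefore
\begin{align}\label{cylhol}
(\rho_i\otimes\bar\rho_i)\oplus\C^2,
\end{align}
with trivial action on $\C^2$. For $g$, the trace of the holonomy around a loop $\{t\}\times\gamma$ does not depend on $t$, because the connection is flat. As $t\to\infty$, this trace converges to the corresponding trace for the cylinder. So $R|_{\pi_1(Y_i)}$ has the same character as \eqref{cylhol}.

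It follows that $R^\tau|_{\pi_1(Y_i)}$ has the character of $(\rho_i^\tau\otimes\bar\rho_i^{\,\tau})\oplus\C^2$. By Lemma \ref{borel},
\begin{align}\label{bv}
b\big(R^\tau|_{\pi_1(Y_i)}\big)=c_0\,v_\tau(Y_i),
\end{align}
while $b$ vanishes on each flat or spherical cross-section. Now choose a Hermitian metric on the flat bundle over $M$ with holonomy $R^\tau$. Stokes' theorem for $\tr\theta^3$, on the compact manifold obtained by truncating the ends, gives the result.
\end{proof}

We next use the volume rigidity theorem of Gromov, Thurston and Goldman \cite[Theorem 6.1]{Dun}. Together with Mostow rigidity, it says that a representation $R:\Gamma\to PSL(2,\C)$ with $\vol(R)=-\Vol(Y)$ is conjugate to $\bar\rho$.

\begin{proposition}\label{nonzero}
If $k\neq\bar k$, then $v_\tau(Y)\neq0$ for some $\tau\in\Aut(\C)$.
\end{proposition}

\begin{proof}
The fields $k$ and $\bar k$ have the same degree, so $\bar k\not\subset k$. Choose $\tau$ which fixes $k$ pointwise but does not fix $\bar k$ pointwise. By Lemma \ref{sign}, $\vol(\rho^\tau)=\Vol(Y)$. If $v_\tau(Y)=0$, then $\vol(\bar\rho^{\,\tau})=-\Vol(Y)$, so $\bar\rho^{\,\tau}$ is conjugate to $\bar\rho$ in $PSL(2,\C)$. Then $\tau$ fixes every $\tr\bar\rho(\gamma^2)$. These numbers generate $\bar k$, which is a contradiction.
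\end{proof}

\section{Arithmetic cross-sections}\label{arithsec}

In this section $Y$ is arithmetic. By \cite[Chapter 8]{MR}, the field $k$ has exactly one complex place. Moreover $\rho(\Gamma)$ is commensurable with the group of norm one elements of an order in a quaternion division algebra $A$ over $k$, and $A$ is ramified at every real place. Consequently,
\begin{align}\label{bounded}
\rho^{\sigma}\text{ is bounded whenever }\sigma\in\Aut(\C)\text{ and }\sigma(k)\subset\R.
\end{align}

\begin{proposition}\label{arithU}
If $k\neq\bar k$, then $Y$ satisfies {\rm(U)}.
\end{proposition}

\begin{proof}
Choose $\tau$ which fixes $k$ pointwise but not $\bar k$, and let $\sigma=\tau c$. Then $\sigma|_k\neq c|_k$. Also $\sigma|_k$ is not the identity: otherwise $\tau(\bar x)=x=\tau(x)$ for all $x\in k$, and $k$ would be real. So $\sigma|_k$ is a real embedding, and $\bar\rho^{\,\tau}=\rho^\sigma$ is bounded by \eqref{bounded}.
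\end{proof}

\begin{proposition}\label{converse}
If $k=\bar k$, then $H^1_C(Y')\neq0$ for some finite cover $Y'$.
\end{proposition}

\begin{proof}
The field $k_0=k\cap\R$ is totally real and $[k:k_0]=2$. One real place $v_0$ of $k_0$ lies below the complex place of $k$, and the others split. Let $S$ be a nonempty finite set of finite places of $k_0$ containing all those below the finite ramification of $A$.

By weak approximation, there is a totally imaginary quadratic extension $F_0/k_0$ such that, for $v\in S$, the algebra $F_{0,v}$ is a field which does not embed over $k_{0,v}$ in any $k_w$ with $w|v$. Then $F=F_0k$ is quadratic over $k$, and $F_w$ is a field for every $w$ above $S$. Let $\iota$ generate $\operatorname{Gal}(F/k)=\operatorname{Gal}(F_0/k_0)$.

We prescribe local characters as follows. On $F_{0,v_0}^\times=\C^\times$ take $(z/|z|)^2$, and at the other infinite places take $z/|z|$. For $v\in S$, take a character $\psi_v$ of the local units such that $\psi_v/(\psi_v\circ\iota)$ has order greater than $2$. The product of these characters has finite order on the units of $F_0$, since the units of $k_0$ have finite index there. By Chevalley's theorem \cite{Che}, every finite-index subgroup of the units contains a congruence subgroup of modulus prime to $S$. Hence the prescribed characters extend to a unitary Hecke character $\chi_0$ of $F_0$.

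Put $\chi=\chi_0\circ N_{F/F_0}$. For $w$ above $S$ we have $\chi_w\neq\chi_w\circ\iota$, because the local norm group has index at most $2$. Automorphic induction \cite[\S12]{JL} thus gives a cuspidal representation $\pi$ of $GL(2)$ over $k$. It is supercuspidal above $S$, and it is the discrete series of weight $2$ at each real place. At the complex place it is induced from the pair of characters $(z/|z|)^{\pm2}$.

By the Jacquet--Langlands correspondence \cite[\S16]{JL}, $\pi$ transfers to $A^\times$, and the transfer is one-dimensional at the real places. Restrict its automorphic forms to $SL(2,\C)$ at the complex place. We find that the principal series $\pi_0$ induced from $\operatorname{diag}(z,z^{-1})\mapsto(z/|z|)^4$ occurs in $L^2(\rho(\Gamma')\backslash SL(2,\C))$, for some subgroup $\Gamma'\subset\Gamma$ of finite index.

The representation $\pi_0$ has nonzero relative Lie algebra cohomology in degree one with coefficients in $\C^2\otimes\overline{\C^2}$ \cite[\S3]{Har}. Matsushima's formula \cite[Chapter VII]{BW} gives $H^1(\Gamma',\R^{3,1})\neq0$. The result follows from Proposition \ref{codazzi}.
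\end{proof}

\section{Surgeries on the figure-eight knot}\label{eightsec}

The group $G$ of the figure-eight knot is generated by two conjugate meridians $a$ and $b$. Let $\lambda$ be the longitude commuting with $a$. An irreducible representation $R:G\to SL(2,\C)$ is determined up to conjugacy by $x=\tr R(a)$ and $z=\tr R(ab)$. These satisfy the classical relations
\begin{align}\label{char}
z^2-(1+x^2)z+2x^2-1=0,\qquad\tr R(\lambda)=x^4-5x^2+2;
\end{align}
see \cite{GM,CCGLS}. Let $m$ and $\ell$ be the eigenvalues of $R(a)$ and $R(\lambda)$ on a common eigenvector. The second relation becomes
\begin{align}\label{Apoly}
\ell+\ell^{-1}=m^4-m^2-2-m^{-2}+m^{-4}.
\end{align}
From \eqref{char} we compute
\begin{align*}
(2z-1-x^2)^2&=(x^2-1)(x^2-5),\\
(\ell-\ell^{-1})^2&=(m^2-m^{-2})^2(x^2-1)(x^2-5).
\end{align*}
Since $(x^2-1)(x^2-5)$ is not a square in $\C(m)$, the curve of pairs $(m,z)$ is irreducible, and so is the curve \eqref{Apoly}. Thus, with a sign independent of $R$,
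\begin{align}\label{zform}
2z-1-x^2=\pm\frac{\ell-\ell^{-1}}{m^2-m^{-2}}\qquad\text{whenever }m^4\neq1.
\end{align}
In particular, $(m,\ell)$ determines $R$ up to conjugacy when $m^4\neq1$.

\begin{lemma}\label{unitary}
If $R$ is irreducible and $-1<x<1$, then $R$ is conjugate into $SU(2)$.
\end{lemma}

\begin{proof}
By \eqref{char}, $z$ is real and $z<3$. The commutator identity gives
\begin{align*}
\tr R([a,b])=2x^2+z^2-x^2z-2=z-1<2.
\end{align*}
Conjugate so that $R(a)=\operatorname{diag}(e^{i\phi},e^{-i\phi})$, and write $R(b)=\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$. Since $x$ and $z$ are real, $s=\bar p$. Also $\tr R([a,b])=2+4qr\sin^2\phi$, so $qr<0$. A diagonal conjugation now arranges $r=-\bar q$.
\end{proof}

\begin{proposition}\label{half}
The manifold obtained by $1/2$-surgery is non-arithmetic and satisfies {\rm(U)}.
\end{proposition}

\begin{proof}
This manifold is hyperbolic \cite[Chapter 4]{Thu}. Its holonomy $\rho$ satisfies $\rho(a\lambda^2)=1$, so $m=\ell^{-2}$. Since $\rho(\lambda)$ is loxodromic, $|\ell|\neq1$. Put $s=\ell+\ell^{-1}$. Then $x=s^2-2$, and \eqref{zform} shows that $z\in\Q(s)$. Hence all traces lie in $\Q(s)$. In particular $k\subset\Q(s)$, and $s$ is not real.

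Equation \eqref{Apoly} becomes $(s+2)f(s)=0$, where
\begin{align}
f(s)=s^7-2s^6-4s^5+8s^4+3s^3-6s^2-1.
\end{align}
Modulo $2$ this is $s^7+s^3+1$, which is irreducible. So $f$ is irreducible over $\Q$. The signs of $f$ at the points $-2,-\sqrt2,-1,1,\sqrt2,2,+\infty$ are
\begin{align*}
-,\ +,\ -,\ -,\ +,\ -,\ +.
\end{align*}
Thus $f$ has five real roots, and the other two are $s$ and $\bar s$. Its Galois group contains a $7$-cycle and a transposition, so it is $S_7$.

Choose $\tau$ which fixes $s$ and sends $\bar s$ to the root in $(1,\sqrt2)$. Then $\tau$ fixes $k$, and $\bar\rho^{\,\tau}$ has $x\in(-1,0)$. By Lemma \ref{unitary}, (U) holds.

Finally, the root of $f$ in $(2,\infty)$ gives a real embedding of $k$ for which the corresponding conjugate of $\rho$ is unbounded. By \eqref{bounded}, the manifold is not arithmetic.
\end{proof}

For the orbifolds $O_n$, substitute $\ell=u/m$ in \eqref{Apoly}. This gives $P(u,m)=0$, where
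\begin{align}\label{P}
P(u,m)=u(m^8-m^6-2m^4-m^2+1)-u^2m^3-m^5.
\end{align}
Let $\Q^c$ be the field generated by all roots of unity.

\begin{proposition}\label{twotrans}
For all but finitely many roots of unity $\zeta$, the polynomial $P(\zeta,m)$ has eight distinct roots, and $\operatorname{Gal}(\overline\Q/\Q^c)$ acts $2$-transitively on them.
\end{proposition}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{proposition}\label{orb}
For large $n$, every closed oriented manifold covering $O_n$ satisfies {\rm(U)}.
\end{proposition}

\begin{proof}
For large $n$, the orbifold $O_n$ is hyperbolic by Thurston's Dehn surgery theorem \cite{Thu}. Since $H^2(G;\mathbb Z/2)=0$, its holonomy lifts to an irreducible representation $\rho:G\to SL(2,\C)$. The element $\rho(a\lambda)$ has order $n$ in $PSL(2,\C)$. Choose a common eigenvector, with eigenvalues $(m_1,\ell_1)$. Then $\zeta=m_1\ell_1$ is a root of unity of order at least $n$, and $P(\zeta,m_1)=0$.

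We take $n>12$ and large enough for Proposition \ref{twotrans} to apply. No root $m$ of $P(\zeta,\cdot)$ satisfies $m^4=1$, for then \eqref{Apoly} would give $\ell=\pm1$ and $\zeta^4=1$. So each root corresponds to at most one conjugacy class of irreducible representations with $m\ell=\zeta$.

On one of its eigenvectors, $\bar\rho$ has eigenvalues $(\bar m_1^{-1},\bar\ell_1^{-1})$, whose product is again $\zeta$. Thus $m_2=\bar m_1^{-1}$ is a root. We have $m_2\neq m_1$, since $\rho$ has non-real traces.

Write $\zeta=e^{i\psi}$. The number $e^{i\phi}$ is a root of $P(\zeta,\cdot)$ exactly when
\begin{align*}
\cos(\psi-\phi)=\cos4\phi-\cos2\phi-1.
\end{align*}
The right side equals $-1$ at $\phi=\pi/3$ and $1$ at $\phi=\pi/2$. So there is a solution $\phi\in[\pi/3,\pi/2]$. It is not an endpoint, because $\zeta^{12}\neq1$. Let $m_3=e^{i\phi}$, so that $m_3+m_3^{-1}\in(0,1)$. By Lemma \ref{unitary}, $m_3\neq m_1$, since $\rho$ is unbounded.

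By Proposition \ref{twotrans}, some $\tau\in\Aut(\C)$ fixes $\zeta$ and $m_1$ and sends $m_2$ to $m_3$. Then $\rho^\tau$ is conjugate to $\rho$, so $\tau$ fixes all traces of $\rho$. The representation $\bar\rho^{\,\tau}$ has $x\in(0,1)$, so it is bounded by Lemma \ref{unitary}. This proves (U) for every torsion-free subgroup of finite index in the orbifold group.
\end{proof}

\section{Completion of proofs}\label{proofsec}

\begin{proof}[Proof of Theorem \ref{vanish}]
By Lemma \ref{comm} we may assume that $Y'=Y$. After complexifying, $V$ is a sum of representations
\begin{align*}
V_{a,b}=S^a\rho\otimes S^b\bar\rho,\qquad(a,b)\neq(0,0).
\end{align*}
If $a=0$, then $V_{a,b}$ is the complex conjugate of $S^b\rho$. Lemma \ref{transport} and Proposition \ref{acyclic} show that its first cohomology vanishes.

If $a\geq1$, take $\tau$ as in (U). By Lemma \ref{sign},
\begin{align*}
V_{a,b}^\tau\cong S^a\rho\otimes U,\qquad U=\epsilon^a\,S^b\bar\rho^{\,\tau}.
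\end{align*}
The representation $U$ is bounded, so it preserves a Hermitian inner product. Proposition \ref{acyclic} gives $H^1(\Gamma,V^\tau_{a,b})=0$, and Lemma \ref{transport} gives $H^1(\Gamma,V_{a,b})=0$. The last assertion follows from Proposition \ref{codazzi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Part (a) follows from \eqref{AV}. For (b), we have the decompositions
\begin{align*}
\mathfrak{so}(4,1)=\mathfrak{so}(3,1)\oplus\R^{3,1},\qquad\mathfrak{sl}(4,\R)\cong\mathfrak{su}(3,1)\cong\mathfrak{so}(3,1)\oplus S^2_0\R^{3,1}
\end{align*}
of $SO(3,1)$-modules. None has a trivial summand, so the first cohomology with these coefficients vanishes by Theorem \ref{vanish}. Weil's theorem \cite{Weil} gives local rigidity of the holonomy. The Ehresmann--Thurston principle \cite{Thu} then gives local rigidity of the geometric structures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
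Let $d>0$ be the sum of the degrees of the hyperbolic cross-sections over $Y$. Proposition \ref{stokes} gives $d\,v_\tau(Y)=0$ for every $\tau$. By Proposition \ref{nonzero}, $k=\bar k$.

Now let $X$ be an oriented hyperbolic $4$-manifold of finite volume whose totally geodesic boundary is a closed manifold $Y'$ commensurable with $Y$. A collar of $Y'$ has metric $dr^2+\cosh^2r\,g_{Y'}$, which is conformal to a product. So we may attach a half-cylinder along $Y'$. Each cusp of $X$ is conformal to a half-cylinder with flat cross-section. We obtain an AC, LCF manifold whose only hyperbolic cross-section is $Y'$. By the first part, the invariant trace field of $Y'$ is closed under conjugation. That field is $k$ or $\bar k$, so $k=\bar k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Let $p_1,p_2,\dots$ be distinct primes, let $\omega=e^{2\pi i/3}$, and put $k_j=\Q(\omega p_j^{1/3})$. This cubic field has one complex place. A quaternion algebra over $k_j$ ramified at the real place and at one finite place yields a closed arithmetic manifold $Y_j$ with invariant trace field $k_j$ \cite[Chapter 8]{MR}.

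By Kummer theory, there is a $\tau_j$ which fixes $\omega$ and every $p_i^{1/3}$ with $i\neq j$, and which multiplies $p_j^{1/3}$ by $\omega$. For $i\neq j$ it fixes $k_i$ and $\bar k_i$, so $v_{\tau_j}(Y_i)=0$ by Lemma \ref{sign}. On $k_j$ it agrees with complex conjugation, and it sends $\bar k_j$ into $\R$. By Lemma \ref{sign} and \eqref{bounded},
\begin{align*}
v_{\tau_j}(Y_j)=-\Vol(Y_j)\neq0.
\end{align*}
Now apply Proposition \ref{stokes} with $\tau=\tau_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arith}]
Proposition \ref{arithU} gives (a)$\Rightarrow$(b), Theorem \ref{vanish} gives (b)$\Rightarrow$(c), and Proposition \ref{converse} gives (c)$\Rightarrow$(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonarith}]
Part (a) is Proposition \ref{half}. In part (b), condition (U) is Proposition \ref{orb}. The orbifolds $O_n$ are distinct and have bounded volume, so only finitely many are arithmetic by Borel's theorem \cite{Bor}. The invariant trace field of $O_n$ contains $\zeta^2+\zeta^{-2}$, where $\zeta^2$ is a primitive $n$th root of unity. Its degree therefore tends to infinity with $n$, and infinitely many commensurability classes occur.
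\end{proof}

\section{The gluing problem}\label{gluesec}

We finish with the consequences for gluing self-dual manifolds along a neck $[-L,L]\times Y'$, where $Y'$ is commensurable with a manifold satisfying (U).

The first concerns the neck. In \cite{AV}, the elements of $H^2_+(\R\times Y')$ are of two kinds. Harmonic $1$-forms give solutions independent of $t$, and Codazzi tensors give solutions which oscillate like $\cos t$ and $\sin t$. Theorem \ref{vanish} excludes the second kind. The space $H^2_+$ of the neck is therefore determined by $b_1(Y')$ alone. The decay estimates of \cite[\S1.2]{AV}, which assume $b_1(Y')=0$ and $H^1_C(Y')=0$, apply to every rational homology sphere in the commensurability class.

The second concerns the pieces. By Theorem \ref{fill}, a self-dual AC manifold with a single end over $Y'$ has $W^+\not\equiv0$. There is also a version for closed manifolds.

\begin{proposition}
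Suppose that $k\neq\bar k$. Let $M^4$ be a closed oriented LCF manifold containing an open set conformal to $(-L,L)\times Y$. Then $[Y]\neq0$ in $H_3(M;\R)$. In particular, the neck does not separate $M$.
\end{proposition}

\begin{proof}
Let $R$ be the holonomy of $M$, and take $\tau$ from Proposition \ref{nonzero}. The closed form $\tr\theta^3$ associated with $R^\tau$ is defined on all of $M$. As in \eqref{bv}, its integral over $Y$ is $c_0v_\tau(Y)\neq0$.
\end{proof}

\begin{remark}
Nonseparating necks do occur, as the LCF manifold $S^1\times Y$ shows. For the same reason, our argument does not decide whether such a $Y$ can be a nonseparating totally geodesic hypersurface in a closed hyperbolic $4$-manifold.
\end{remark}

\appendix

\section{The Galois group of $P$}\label{app}

We use the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier \cite[Corollary 1]{DZ}. It states that if $Q\in\Q^c[u,y]$ and $Q(t^N,y)$ is irreducible in $\Q^c[t,y]$ for every $N\geq1$, then $Q(\zeta,y)$ is irreducible in $\Q^c[y]$ for all but finitely many roots of unity $\zeta$.

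\begin{proof}[Proof of Proposition \ref{twotrans}]
The curve \eqref{Apoly} is irreducible, so $P$ is irreducible over $\C(u)$. Its Galois group $\mathcal G\subset S_8$ over $\C(u)$ is therefore transitive.

By \eqref{P}, the Newton polygon of $P$ at $u=0$ has vertices $(0,1)$, $(5,0)$ and $(8,1)$. So five roots have order $u^{1/5}$ and three have order $u^{-1/3}$. The monodromy around $u=0$ has cycle type $(5,3)$, and $\mathcal G$ contains a $5$-cycle and a $3$-cycle. A transitive imprimitive subgroup of $S_8$ has order prime to $5$, so $\mathcal G$ is primitive. By Jordan's theorem, $\mathcal G\supset A_8$.

If $u=t^N$, the Galois group over $\C(t)$ is a normal subgroup of $\mathcal G$ with cyclic quotient. It still contains $A_8$, and so it is $2$-transitive.

Let $\mu_1,\dots,\mu_8$ be the roots of $P$. Choose an integer $r$ for which the $56$ elements $\mu_i+r\mu_j$, $i\neq j$, are distinct. Each $u\mu_i$ is integral over $\Q[u]$, so
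\begin{align*}
Q(u,y)=\prod_{i\neq j}\big(y-u(\mu_i+r\mu_j)\big)
\end{align*}
lies in $\Q[u,y]$. It is monic in $y$, and by $2$-transitivity $Q(t^N,y)$ is irreducible over $\C$ for every $N$.

Hence $Q(\zeta,y)$ is irreducible over $\Q^c$ for all but finitely many $\zeta$. Its $56$ roots are then distinct and are permuted transitively by $\operatorname{Gal}(\overline\Q/\Q^c)$. They are indexed by the ordered pairs of roots of $P(\zeta,m)$, which proves the proposition.
\end{proof}

\begin{thebibliography}{CCGLS94}

\bibitem[AV15]{AV} A.~G. Ache and J.~A. Viaclovsky, \emph{Asymptotics of the self-dual deformation complex}, J. Geom. Anal. \textbf{25} (2015), 951--1000.

\bibitem[Ago13]{Agol} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[BEG94]{BEG} T.~N. Bailey, M.~G. Eastwood, and A.~R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. \textbf{24} (1994), 1191--1217.

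\bibitem[BV13]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

\bibitem[Bor81]{Bor} A. Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981), 1--33.

\bibitem[BW00]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Che51]{Che} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951), 36--44.

\bibitem[Clo87]{Clo} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups of $SL(2n)$ and the first Betti number of arithmetic $3$-manifolds}, Duke Math. J. \textbf{55} (1987), 475--486.\bibitem[CCGLS94]{CCGLS} D. Cooper, M. Culler, H. Gillet, D.~D. Long, and P.~B. Shalen, \emph{Plane curves associated to character varieties of $3$-manifolds}, Invent. Math. \textbf{118} (1994), 47--84.

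\bibitem[CLT07]{CLT} D. Cooper, D.~D. Long, and M.~B. Thistlethwaite, \emph{Flexing closed hyperbolic manifolds}, Geom. Topol. \textbf{11} (2007), 2413--2440.

\bibitem[Cul86]{Cul} M. Culler, \emph{Lifting representations to covering groups}, Adv. Math. \textbf{59} (1986), 64--70.

\bibitem[DF89]{DF} S. Donaldson and R. Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity \textbf{2} (1989), 197--239.

\bibitem[Dun99]{Dun} N.~M. Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. \textbf{136} (1999), 623--657.

\bibitem[DZ07]{DZ} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007), 527--554.

\bibitem[Flo91]{Floer} A. Floer, \emph{Self-dual conformal structures on $l\mathbb{CP}^2$}, J. Differential Geom. \textbf{33} (1991), 551--573.

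\bibitem[GM93]{GM} F. Gonz\'alez-Acu\~na and J.~M. Montesinos-Amilibia, \emph{On the character variety of group representations in $SL(2,\C)$ and $PSL(2,\C)$}, Math. Z. \textbf{214} (1993), 627--652.

\bibitem[Har87]{Har} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $GL_2$}, Invent. Math. \textbf{89} (1987), 37--118.

\bibitem[JL70]{JL} H. Jacquet and R.~P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[JM87]{JM} D. Johnson and J.~J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987, 48--106.

\bibitem[Kap94]{Kap} M. Kapovich, \emph{Deformations of representations of discrete subgroups of $SO(3,1)$}, Math. Ann. \textbf{299} (1994), 341--354.

\bibitem[KRS18]{KRS} A. Kolpakov, A.~W. Reid, and L. Slavich, \emph{Embedding arithmetic hyperbolic manifolds}, Math. Res. Lett. \textbf{25} (2018), 1305--1328.

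\bibitem[KS01]{KS} A. Kovalev and M. Singer, \emph{Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. \textbf{11} (2001), 1229--1281.

\bibitem[LS86]{LS} J.-P. Labesse and J. Schwermer, \emph{On liftings and cusp cohomology of arithmetic groups}, Invent. Math. \textbf{83} (1986), 383--401.

\bibitem[Laf83]{Laf} J. Lafontaine, \emph{Modules de structures conformes plates et cohomologie de groupes discrets}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{297} (1983), 655--658.

\bibitem[LR00]{LR00} D.~D. Long and A.~W. Reid, \emph{On the geometric boundaries of hyperbolic $4$-manifolds}, Geom. Topol. \textbf{4} (2000), 171--178.

\bibitem[LR01]{LR01} D.~D. Long and A.~W. Reid, \emph{Constructing hyperbolic manifolds which bound geometrically}, Math. Res. Lett. \textbf{8} (2001), 443--455.

\bibitem[MR03]{MR} C. Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Math. 219, Springer, 2003.

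\bibitem[MM63]{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. (2) \textbf{78} (1963), 365--416.

\bibitem[NY95]{NY} W.~D. Neumann and J. Yang, \emph{Rationality problems for $K$-theory and Chern--Simons invariants of hyperbolic $3$-manifolds}, Enseign. Math. (2) \textbf{41} (1995), 281--296.

\bibitem[Rag65]{Rag} M.~S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math. \textbf{87} (1965), 103--139.

\bibitem[Sca02]{Sca} K.~P. Scannell, \emph{Local rigidity of hyperbolic $3$-manifolds after Dehn surgery}, Duke Math. J. \textbf{114} (2002), 1--14.

\bibitem[Thu79]{Thu} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem[Wei64]{Weil} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2) \textbf{80} (1964), 149--157.

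\end{thebibliography}
\end{document}
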